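\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{defn*}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem{lemma}{Lemma}

\newcommand{\U}{\mathbf{U}}
\newcommand{\s}{\mathbf{S}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Kat}{\mathrm{Kat}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vep}{\varepsilon}
\newcommand{\hull}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Big Ramsey degrees of the Urysohn sphere: An exact description.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the big Ramsey degrees of the Urysohn sphere. The degree of a finite metric space $A$ is the compact space of maximal chains of certain polytopes of Kat\v{e}tov maps on $A$, and oscillation stability is the case where $A$ is a point. More generally, we determine the big Ramsey degrees of every bounded uncountable Urysohn space and of every Urysohn space with finitely many distances.
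\end{abstract}

\maketitle

\section{Introduction.}

This paper describes what becomes of the oscillation stability of the Urysohn sphere when finite configurations are coloured instead of points. A \emph{Urysohn space} $\U_R$ is a complete separable ultrahomogeneous metric space with distance set $R$ into which every finite metric space with distances in $R$ embeds. The \emph{Urysohn sphere} is $\s=\U_{[0,1]}$, and $\s_m$ is the countable space obtained for $R=\{0,1/m,\dots,1\}$. A metric space is \emph{oscillation stable} if every bounded uniformly continuous real function on it has arbitrarily small oscillation on isometric copies of the space. It is \emph{indivisible} if every finite colouring of its points is constant on some copy. Lopez-Abad and Nguyen Van Th\'e \cite{LN} proved that $\s$ is oscillation stable if and only if all the $\s_m$ are indivisible. Both statements were established soon afterwards:

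\begin{thm*}[Nguyen Van Th\'e--Sauer \cite{NS}]
Every $\s_m$ is indivisible, and $\s$ is oscillation stable.
\end{thm*}

Call $R\neq\{0\}$ \emph{admissible} if $\U_R$ exists, $R$ is compact, and $R$ either is finite or accumulates at $0$. By \cite{Sa1}, the distance set of every bounded uncountable Urysohn space is admissible.

\begin{thm*}[Sauer \cite{Sa2,Sa3}]
If $R$ is admissible, then $\U_R$ is oscillation stable.
\end{thm*}

For pairs of points, some colours can no longer be avoided. Big Ramsey degrees \cite{KPT} measure this, and we use their metric version, due to Bice, de Rancourt, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BRHK1}. An \emph{embedding} is a distance preserving map, and $\Emb(\U_R)$ is the set of self-embeddings of $\U_R$. Let $\Omega$ be either a finite power of $\U_R$ or the set $\Emb(A,\U_R)$ of embeddings of a finite space $A$, with the supremum metric. A \emph{colouring} of $\Omega$ is a $1$-Lipschitz map into a compact metric space. A colouring $\chi:\Omega\to K$ is a \emph{big Ramsey colouring} if it is:
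\begin{itemize}
\item \emph{persistent}: $\chi(f\circ\Omega)$ is dense in $K$ for every $f\in\Emb(\U_R)$;
\item \emph{universal}: for every colouring $\psi:\Omega\to L$, every $f\in\Emb(\U_R)$ and every $\vep>0$, there are $g\in\Emb(\U_R)$ and a $1$-Lipschitz $h:K\to L$ such that $\psi$ and $h\circ\chi$ are within $\vep$ on $f\circ g\circ\Omega$.
\end{itemize}
The space $K$ is then unique up to isometry, and is the \emph{big Ramsey degree} of $\Omega$, or of $A$. When $R$ is finite, $|K|$ is the usual big Ramsey degree for colourings of embeddings. The following result is announced in \cite{BRHK1}.

\begin{thm*}[Bice--de Rancourt--Hubi\v{c}ka--Kone\v{c}n\'y]
Every finite power $\s^n$ admits a big Ramsey colouring.
\end{thm*}

For $n>1$ their argument is not constructive, and they leave the identification of the degree open. The discrete situation is similar. The degrees in $\s_m$ are finite \cite{BCHKNV}. Exact values are known for the Rado graph $\s_2$ \cite{LSV}, for finitely constrained binary free amalgamation classes \cite{BCDHKVZ}, which cover $\s_3$, and for ultrametric spaces \cite{N}. To our knowledge they were not known for $\s_m$ with $m\geq4$.

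\medskip
\textbf{Question.} What are the big Ramsey degrees of $\s$, of the spaces $\s_m$, and more generally of $\U_R$ for admissible $R$?
\medskip

We answer this question in full. Let $(A,d)$ be a nonempty finite pseudometric space with distances in $R$. A \emph{cell} of $A$ is a set of the form
\[\{z\in R^A:\ \forall a,b\in A\ \ |z(a)-z(b)|\leq \ell(a,b)\ \text{ and }\ z(a)+z(b)\geq u(a,b)\},\]
where $\ell,u:A\times A\to R$ satisfy $\ell\leq d\leq u$. Let $\cP(A)$ be the set of cells, ordered by inclusion. For $R=[0,1]$ the cells are polytopes, and we equip $\cP(A)$ with the Hausdorff metric of the supremum norm.

\begin{thm}\label{thm:sphere}
The big Ramsey degree of $A$ in $\s$ is the space of maximal chains of $\cP(A)$, with the Hausdorff metric. The degree of $\s^n$ is the union of these spaces over all $[0,1]$-valued pseudometrics on $n$ points, again with the Hausdorff metric.
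\end{thm}

When $A$ is a point, the cells are the intervals $[c,1]$ with $0\leq c\leq 1/2$. There is a single maximal chain, and this is the oscillation stability of $\s$.

\begin{thm}\label{thm:Sm}
Let $m\geq2$ and let $A$ be an $n$-point subspace of $\s_m$. The big Ramsey degree of $A$ in $\s_m$ is $2^{n-1}$ times the number of maximal chains of the finite poset $\cP(A)$.
\end{thm}

Both results come from a single theorem. Certain pairs of consecutive cells will be called \emph{forks}, and a \emph{diary} amounts to a maximal chain of cells together with one binary choice at each of its forks. The precise definitions are in Section \ref{sec:diaries}.

\begin{thm}\label{thm:main}
Let $R$ be admissible. The big Ramsey degree of $A$ in $\U_R$ is the space $\cD(A)$ of diaries on $A$, with the Hausdorff metric. In particular, if $R$ is finite, this degree has $\sum_C 2^{\varphi(C)}$ points, where $C$ ranges over the maximal chains of $\cP(A)$ and $\varphi(C)$ is the number of forks of $C$.
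\end{thm}

The only Ramsey-theoretic input is the Carlson--Simpson theorem, whose use for big Ramsey degrees goes back to Hubi\v{c}ka \cite{Hu}. Our space of words is an adaptation to general $R$ of the one in \cite{BRHK2}. Chains of cells are analogous to the chains of convex sets, or ``pumpkins'', which describe the degrees of $\ell_\infty$ in \cite{BRHK1}. The word ``diary'', and the principle of recording minimal changes of age one at a time, come from \cite{BCDHKVZ}. What we add is the analysis of cells and of their minimal changes, a saturation argument which makes the upper bound sharp, and the matching lower bound.

Section \ref{sec:diaries} defines diaries and reduces Theorem \ref{thm:main} to an upper and a lower bound, which are proved in Section \ref{sec:bounds}. Section \ref{sec:results} derives Theorems \ref{thm:sphere} and \ref{thm:Sm}, and Section \ref{sec:open} lists open problems. A compactness statement is proved in the Appendix.

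\section{Diaries.}\label{sec:diaries}

Fix an admissible $R$, and put $M=\max R$ and $\U=\U_R$. For $r,r'\in R$ let
\[r\oplus r'=\max\big(R\cap[0,r+r']\big),\qquad r\ominus r'=\min\big(R\cap[\,|r-r'|,M]\big).\]
The operation $\oplus$ is associative. Indeed, $\U$ contains points $s_0,\dots,s_3$ with consecutive distances $r,r',r''$ such that $d(s_0,s_2)=r\oplus r'$ and $d(s_0,s_3)=(r\oplus r')\oplus r''$. The triangle inequality gives $(r\oplus r')\oplus r''\leq r\oplus(r'\oplus r'')$, and the converse follows by symmetry.

For $r''\in R$, we have $r\ominus r'\leq r''$ exactly when $r\leq r'\oplus r''$ and $r'\leq r\oplus r''$. So $\ominus$ is a metric on $R$, for which $\oplus$ is $1$-Lipschitz in each variable. Since $R$ is admissible, $\ominus$ induces the usual topology, and so $\oplus$ commutes with suprema and infima. We equip $R^X$ with the metric $\rho(z,z')=\sup_x z(x)\ominus z'(x)$. All Hausdorff distances are written $d_H$, and $(Z)_r$ is the set of points at distance at most $r$ from some point of $Z$.

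All pseudometric spaces have distances in $R$. A map $z:X\to R$ is \emph{Kat\v{e}tov} if $z(x)\ominus z(x')\leq d(x,x')\leq z(x)\oplus z(x')$ for all $x,x'$, and $\Kat(X)$ is the set of these maps. Every Kat\v{e}tov map on a finite subset of $\U$ is the distance to some point of $\U$. Hence every separable space embeds into $\U$, and the embedding can be prescribed on a finite set. We fix an injective dense sequence $(v_i)_{i\in\omega}$ in $\U$ and put $V_j=\{v_i:i<j\}$.

\subsection{Hulls and cells.}

For a nonempty $Z\subset R^X$, set
\[\ell_Z(x,x')=\sup_{z\in Z}z(x)\ominus z(x'),\qquad u_Z(x,x')=\inf_{z\in Z}z(x)\oplus z(x').\]
Then
\begin{equation}\label{eq:tri}
\ell_Z(x,x'')\leq\ell_Z(x,x')\oplus\ell_Z(x',x''),\qquad u_Z(x,x'')\leq\ell_Z(x,x')\oplus u_Z(x',x'').
\end{equation}
The \emph{hull} $\hull Z$ consists of all $z\in R^X$ such that $z(x)\ominus z(x')\leq\ell_Z(x,x')$ and $z(x)\oplus z(x')\geq u_Z(x,x')$ for all $x,x'$. It has the same $\ell$ and $u$ as $Z$, it contains the constant $M$, and it is stable under $z\mapsto z\oplus r$. A \emph{cell} of a space $X$ is a compact hull contained in $\Kat(X)$. For finite $X$ this agrees with the Introduction. The least cell is $\bot=\hull{M}$, and the largest cell of a finite space $A$ is $\Kat(A)$, for which $\ell=u=d$.

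\begin{lemma}\label{lem:hull}
\begin{enumerate}[(a)]
\item If $\emptyset\neq Y\subset X$ and $y\in\hull{Z|_Y}$, then $\tilde y(x)=\inf_{s\in Y}y(s)\oplus\ell_Z(s,x)$ is the largest element of $\hull Z$ extending $y$. Consequently, $\hull{Z\circ\pi}=\hull Z\circ\pi$ for every map $\pi$ into $X$.
\item Let $r\in R$ and $z\in R^X$. If, for all $x,x'$,
\[z(x)\leq z(x')\oplus\ell_Z(x,x')\oplus r\oplus r\quad\text{and}\quad u_Z(x,x')\leq z(x)\oplus z(x')\oplus r\oplus r,\]
then $z\in(\hull Z)_r$. Consequently, for every real $r\geq0$, $Z'\subset(Z)_r$ implies $\hull{Z'}\subset(\hull Z)_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map $\tilde y$ extends $y$ and dominates every extension of $y$ in $\hull Z$. It lies in $\hull Z$ by \eqref{eq:tri}. For the consequence, note that the members of $\hull{Z\circ\pi}$ are constant on the fibres of $\pi$.

(b) Put $z'(x)=\inf_{s}z(s)\oplus r\oplus\ell_Z(s,x)$. Then $z'\leq z\oplus r$, and $z\leq z'\oplus r$ by the first hypothesis. By the second hypothesis and \eqref{eq:tri}, $z'\in\hull Z$. For the consequence, we may assume $r\in R$, because $\rho$ takes its values in $R$. Then $\ell_{Z'}\leq\ell_Z\oplus r\oplus r$ and $u_Z\leq u_{Z'}\oplus r\oplus r$, so each $z\in\hull{Z'}$ satisfies the hypotheses.
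\end{proof}

Let $\cO_k$ be the hull of the $k$ coordinate maps $R^k\to R$. Its members are $1$-Lipschitz, so it is compact. By (a), for any $z_1,\dots,z_k\in R^X$,
\begin{equation}\label{eq:op}
\hull{z_1,\dots,z_k}=\{O(z_1,\dots,z_k):O\in\cO_k\},
\end{equation}
where $O$ is applied pointwise. So finitely many Kat\v{e}tov maps generate a cell. For a finite $F\subset\U$, we write $\hull F$ for the cell of $\U$ generated by $M$ and the maps $d(\cdot,s)$, $s\in F$, and $\ell_F,u_F$ for its two functions. By (b), the cells contained in a given cell form a compact set for $d_H$.

\subsection{Jumps and forks.}

A \emph{jump} is a pair of cells $P\subsetneq P'$ with no cell strictly between them. We then write $\ell,\ell'$ for $\ell_P,\ell_{P'}$, and we call the members of $P'\smallsetminus P$ \emph{new}. Every new $z$ satisfies $\hull{P\cup\{z\}}=P'$, so by Lemma \ref{lem:hull}(b) it lies at distance exactly $d_H(P,P')$ from $P$. Thus the new maps form a compact set, and each of them lies below a pointwise maximal one.

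Choose $\delta\in R$ with $\delta<d_H(P,P')$, taking $\delta>0$ if $R$ is infinite and $\delta=0$ otherwise. If $z$ is new, then so is $z\oplus\delta$. So the maximal new maps take their values in the \emph{finite} set
\[R_\delta=\{r\in R:r\oplus\delta=r\}.\]
Among the maximal new maps, those whose minimum value is least are called \emph{leading}.

A \emph{threshold} is an $e\in R$ with $e\oplus e=e$, required to be positive when $R$ is infinite. A threshold is isolated from the right in $R$. The relation $r\ominus r'\leq e$ is an equivalence relation on $R$ whose classes are intervals, and each relation $\ell_Z(x,x')\leq e$ is an equivalence relation on $X$. For $c\in R_\delta$, the number $e(c)=\max\{r\in R:c\oplus r=c\}$ is a threshold.

\begin{lemma}\label{lem:jump}
Let $(P,P')$ be a jump of $X$, and let $c$ be the minimum value of its leading maps.
\begin{enumerate}[(a)]
\item If $Y\subset X$ is finite and $P|_Y\neq P'|_Y$, then $(P|_Y,P'|_Y)$ is a jump. Restriction to $Y$ is a bijection between the leading maps of the two jumps, and it preserves the minimum.
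\item There are one or two leading maps. If there are two, $z$ and $z'$, then $z^{-1}(c)$ and $z'^{-1}(c)$ are distinct classes of the relation $\ell'\leq e(c)$.
\item Suppose that there are two leading maps, and that $\ell(a,b)\leq e<\ell'(a,b)$ for some $a,b\in X$ and some threshold $e$. Then $c\oplus e=c$, and the leading maps are $c\oplus\ell'(a,\cdot)$ and $c\oplus\ell'(b,\cdot)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $y\in P'|_Y\smallsetminus P|_Y$, its largest extension $\tilde y\in P'$ is new. Hence $\hull{P|_Y\cup\{y\}}=P'|_Y$, and we have a jump. If $z$ is new, then $\hull{P|_Y\cup\{z|_Y\}}=P'|_Y$, so $z|_Y$ is new. The maps $z\mapsto z|_Y$ and $y\mapsto\tilde y$ are monotone, with $\tilde y|_Y=y$ and $z\leq\widetilde{z|_Y}$. So they are mutually inverse on maximal new maps. Finally, $\min\tilde y=\min y$.

(b) Choose $Y=\{a,b\}$, possibly with $a=b$, such that $P|_Y\neq P'|_Y$. The restrictions of the leading maps are pairwise incomparable elements of $R^Y$ with minimum $c$. So there are at most two. If there are two, we may name them so that $z(a)=c<z(b)$ and $z'(b)=c<z'(a)$. Being the largest extension of its restriction,
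\[z=\min\big(c\oplus\ell'(a,\cdot),\ z(b)\oplus\ell'(b,\cdot)\big).\]
So $z^{-1}(c)$ is the class of $a$, and it omits $b$. Symmetrically, $z'^{-1}(c)$ is the class of $b$.

(c) We may use the given pair $\{a,b\}$ in the proof of (b). A map $y\in P'$ is new exactly when $y(a)\ominus y(b)>e$, so $z(b)>c\oplus e$. The map $y=c\oplus e\oplus\ell'(a,\cdot)$ belongs to $P'$ and dominates $z$. It is new, because $y(b)\geq z(b)>c\oplus e=y(a)\oplus e$. By maximality $y=z$. This gives $c\oplus e=c$ and the formula for $z$, and $z'$ is symmetric.
\end{proof}

A jump satisfying the hypothesis of (c) is called a \emph{fork}.

\subsection{Marked chains.}

We consider two kinds of chains $C$ of cells. On a finite space $A$, $C$ is a maximal chain of $\cP(A)$. On $\U$, $C$ contains every $\hull{V_j}$, each of its members is contained in some $\hull{V_j}$, and it is maximal with these properties. In both cases, the members of $C$ below a given member form a compact set, and any two consecutive members form a jump. A \emph{marking} of $C$ chooses at each of these jumps a leading map, its \emph{mark}.

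Let $e$ be a threshold and suppose $d(a,b)>e$. Along $C$, the continuous function $Q\mapsto\ell_Q(a,b)$ increases from $0$ towards $d(a,b)$. Since $e$ is isolated from the right, exactly one jump of $C$ satisfies $\ell(a,b)\leq e<\ell'(a,b)$. Its mark $z$ has $z(a)\ominus z(b)>e$, and we write $a<_eb$ when $z(a)<z(b)$. As the classes of $r\ominus r'\leq e$ are intervals, we have for all $Q\in C$:
\begin{equation}\label{eq:order}
\text{if }\ell_Q(a,a')\leq e,\ \ell_Q(b,b')\leq e\text{ and }\ell_Q(a,b)>e,\text{ then }\ a<_eb\iff a'<_eb'.
\end{equation}

The marking is \emph{coherent} if the following holds at every jump with two leading maps. Let $z$ be the mark, $z'$ the other leading map, and $c$ their minimum. Then $a<_{e(c)}b$ whenever $z(a)=c=z'(b)$. By Lemma \ref{lem:jump}(b) and \eqref{eq:order}, it is enough to check one such pair.

\begin{lemma}\label{lem:count}
Every choice of leading maps at the forks of $C$ extends to exactly one coherent marking.
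\end{lemma}

\begin{proof}
At a jump with one leading map, the mark is forced. Each relation $a<_eb$ is decided at such a jump or at a fork, so all these relations are now determined. At a fork, with $a,b$ as in Lemma \ref{lem:jump}(c), we have $\ell(a,b)\leq e(c)<\ell'(a,b)$. So the fork's own mark compares $a$ and $b$ for $<_{e(c)}$, and coherence is automatic. At any other jump with two leading maps, exactly one of the two satisfies the condition.
\end{proof}

\begin{defn*}
The \emph{diary} of a coherently marked chain $C$ is the family
\[\Delta=C\cup\{P\cup\{z\}:(P,P')\text{ is a jump of }C\text{ with mark }z\}.\]
\end{defn*}

A diary determines its chain and its marks. A diary on a finite space $A$ is a compact family of compact subsets of $R^A$, because only finitely many of its jumps exceed any given size. We equip the set $\cD(A)$ of these diaries with $d_H$. For a finite set $I$, we let $\cD_I$ be the union of the $\cD(A)$ over all pseudometric spaces $A$ on $I$, again with $d_H$. The next statement is proved in the Appendix.

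\begin{prop}\label{prop:compact}
Every sequence in $\cD_I$ has a subsequence $(\Delta_n)$ converging to some $\Delta\in\cD_I$ in the following strong sense: the chains also converge to the chain of $\Delta$, and each relation $a<_eb$ of $\Delta$ holds in $\Delta_n$ for all large $n$. In particular, $\cD_I$ and its closed subsets $\cD(A)$ are compact.
\end{prop}

\subsection{The diary colouring.}

Fix a diary $\Delta_\U$ on $\U$, with chain $C_\U$. For $x\in\Emb(A,\U)$, put
\[\chi(x)=\{B\circ x:B\in\Delta_\U\}\cup\{\Kat(A)\}.\]

\begin{lemma}\label{lem:chi}
The family $\chi(x)$ is a diary on $A$, in which $a<_eb$ if and only if $x(a)<_ex(b)$ in $\Delta_\U$. The resulting map $\chi:\U^I\to\cD_I$ is $1$-Lipschitz.
\end{lemma}

\begin{proof}
After identifying points at distance $0$, we may regard $x$ as an inclusion. Since $(v_i)$ is dense, the cells $\hull{V_j}|_A$ converge to $\Kat(A)$. So $C=\{Q|_A:Q\in C_\U\}\cup\{\Kat(A)\}$ is a compact chain containing $\bot$ and $\Kat(A)$.

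Let $P\subsetneq P'$ be consecutive in $C$. The largest member of $C_\U$ restricting to $P$ and the least one restricting to $P'$ form a jump. By Lemma \ref{lem:jump}(a), $(P,P')$ is a jump too. It follows that $C$ is maximal, since a further cell would have to lie between two consecutive members. By the same lemma, the marks of $C_\U$ restrict to a marking of $C$. This marking induces the same relations $<_e$, and so it is coherent. Its diary is $\chi(x)$.

Finally, $\chi(x)$ is the closure of $\{B\circ x:B\in\Delta_\U\}$. We have $d_H(B\circ x,B\circ y)\leq d(x,y)$, because $B$ consists of Kat\v{e}tov maps.
\end{proof}

Together with Lemma \ref{lem:count}, the following statement contains Theorem \ref{thm:main}.

\begin{thm}\label{thm:colouring}
Let $(\Omega,\cD)$ be $(\Emb(A,\U),\cD(A))$ or $(\U^I,\cD_I)$. Then $\chi:\Omega\to\cD$ is a big Ramsey colouring.
\end{thm}

It rests on two propositions, whose proofs occupy Section \ref{sec:bounds}.

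\begin{prop}\label{prop:upper}
For every colouring $\psi$ of $\Omega$ and every $\vep>0$, there is $g\in\Emb(\U)$ such that
\[\forall x,y\in\Omega\quad d\big(\psi(g\circ x),\psi(g\circ y)\big)\leq d_H\big(\chi(x),\chi(y)\big)+\vep.\]
\end{prop}

\begin{prop}\label{prop:lower}
For every finite $A$ and every $f\in\Emb(\U)$, the set $\chi(f\circ\Emb(A,\U))$ is dense in $\cD(A)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:colouring}]
Persistence is Proposition \ref{prop:lower}. For universality, let $\psi:\Omega\to L$ and $f$ be given. Put $\Psi(x)=(\psi(f\circ x),\chi(f\circ x))\in L\times\cD$, the product having the maximum metric. Let $g_n$ be given by Proposition \ref{prop:upper} for $\Psi$ and $1/n$. For $\Delta\in\cD$, choose $x\in\Omega$ with $d_H(\chi(x),\Delta)\leq1/n$, and set $H_n(\Delta)=\Psi(g_n\circ x)$. Then
\[d(H_n(\Delta),H_n(\Delta'))\leq d_H(\Delta,\Delta')+3/n,\qquad d\big(\Psi(g_n\circ x),H_n(\chi(x))\big)\leq2/n\]
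for all $\Delta,\Delta',x$. By the Arzel\`a--Ascoli argument, a subsequence of $(H_n)$ converges uniformly to a $1$-Lipschitz map $(h,k):\cD\to L\times\cD$. Along this subsequence, uniformly in $x$,
\[\psi(f\circ g_n\circ x)\to h(\chi(x)),\qquad \chi(f\circ g_n\circ x)\to k(\chi(x)).\]
By persistence, $k$ has dense range, so it is onto. A $1$-Lipschitz map of a compact metric space onto itself is an isometry. Hence $h\circ k^{-1}$ is $1$-Lipschitz, and for large $n$ in the subsequence, $\psi$ is within $\vep$ of $h\circ k^{-1}\circ\chi$ on $f\circ g_n\circ\Omega$.
\end{proof}

\section{The two bounds.}\label{sec:bounds}

A surjection $q$ between ordinals is \emph{rigid} if $i\mapsto\min q^{-1}(i)$ is increasing. For $n<k\leq\omega$, let $\RS_n(k)$ be the set of rigid surjections $\omega\to k$ which are the identity on $n$, with the product topology. We use the dual Ramsey theorem over an $n$-letter alphabet:

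\begin{thm*}[Carlson--Simpson {\cite[Theorem 2.2]{CS}}]
Let $n<k<\omega$. For every partition of $\RS_n(k)$ into finitely many Borel sets, there is $p\in\RS_n(\omega)$ such that $\RS_n(k)\circ p$ lies in one piece.
\end{thm*}

\subsection{A space of words.}

Let $W=\{w\in R^\omega:\inf w=0\}$. With the convention $\min\emptyset=M$, put
\[D(w,w')=\sup_t\ \min\Big(w(t)\ominus w'(t),\ \min_{t'<t}w(t')\oplus w'(t')\Big).\]
Thus, for $r\in R$, we have $D(w,w')\leq r$ exactly when every $t$ with $w(t)\ominus w'(t)>r$ is preceded by some $t'$ with $w(t')\oplus w'(t')\leq r$.

\begin{lemma}\label{lem:words}
$(W,D)$ is a separable pseudometric space, and:
\begin{enumerate}[(a)]
\item $D\leq\rho$, and $D(w,w')\leq w(t)\oplus w(t)$ whenever $w$ and $w'$ agree on $\{0,\dots,t\}$.
\item $D(w\circ p,w'\circ p)=D(w,w')$ for all $p\in\RS_0(\omega)$.
\item If $(\kappa_t)_{t\in\omega}$ are Kat\v{e}tov maps on $\U$ with $\inf_t\kappa_t(s)=0$ for all $s$, then $s\mapsto\kappa(s)=(\kappa_t(s))_t$ is an embedding of $\U$ into $W$.
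\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=D(w,w')$ and $r'=D(w',w'')$, and suppose that $w(t)\ominus w''(t)>r\oplus r'$. There is a least $t_0\leq t$ such that $w(t_0)\ominus w'(t_0)>r$ or $w'(t_0)\ominus w''(t_0)>r'$. By symmetry, assume the former. Then $w(t')\oplus w'(t')\leq r$ for some $t'<t_0$, and $w''(t')\leq w'(t')\oplus r'$ by minimality of $t_0$. So $w(t')\oplus w''(t')\leq r\oplus r'$. This proves the triangle inequality.

Item (a) is immediate, and it implies that the eventually null words with values in a countable dense subset of $R$ are dense. Item (b) holds because $D(w,w')$ depends only on the order of first occurrence of the pairs $(w(t),w'(t))$. In (c), the Kat\v{e}tov inequalities give $D(\kappa(s),\kappa(s'))=\sup_t\kappa_t(s)\ominus\kappa_t(s')\leq d(s,s')$, while $\kappa_t(s)\ominus\kappa_t(s')\geq d(s,s')-2\kappa_t(s)$.
\end{proof}

Given $\vep>0$, fix a finite $G\subset R$ containing $0$ and $M$ such that the rounding $\lfloor r\rfloor=\max(G\cap[0,r])$ satisfies $r\ominus\lfloor r\rfloor\leq\vep$ for all $r$. We view an element $w$ of $W^I$ as a sequence of \emph{letters} in $R^I$. Its \emph{$n$-pattern} is the list consisting of the first $n$ letters of $\lfloor w\rfloor$, followed by the distinct letters of the rest of $\lfloor w\rfloor$ in order of first occurrence.

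\begin{lemma}\label{lem:ramsey}
Let $n\in\omega$, let $\iota:W\to\U$ be an embedding, and let $\psi$ be a bounded $1$-Lipschitz map from $\U^I$ into a finite-dimensional space with the supremum norm. There is $p\in\RS_n(\omega)$ such that
\[\|\psi(\iota(w\circ p))-\psi(\iota(w'\circ p))\|\leq3\vep\]
whenever $w,w'\in W^I$ have the same $n$-pattern.
\end{lemma}

\begin{proof}
There are finitely many $n$-patterns $\sigma$, and in each of them every coordinate takes the value $0$. If $\sigma$ has length $k$, then $q\mapsto\psi(\iota(\sigma\circ q))$ is locally constant on $\RS_n(k)$ by Lemma \ref{lem:words}(a). Partition its range into finitely many sets of diameter at most $\vep$. Apply the Carlson--Simpson theorem to the patterns one after another, and compose the resulting rigid surjections. This gives $p$ such that, for every $\sigma$, the values $\psi(\iota(\sigma\circ q\circ p))$ are within $\vep$ of each other.

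If $w$ has pattern $\sigma$, then $\lfloor w\rfloor=\sigma\circ q$ for some $q\in\RS_n(k)$. By Lemma \ref{lem:words}(a), $\psi(\iota(w\circ p))$ is within $\vep$ of $\psi(\iota(\sigma\circ q\circ p))$.
\end{proof}

\subsection{From words to diaries: Proof of Proposition \ref{prop:upper}.}

Lemma \ref{lem:ramsey} makes the colour depend on the order in which all letters first occur. We will arrange that only the letters which enlarge the hull matter. To do so, we insert after each letter the whole current hull, in an order dictated by the past.

Let $I$ be the underlying set of the tuples, and fix $\vep>0$. For a sequence $w=(w_i)_{i\in\omega}$ in some $R^X$ with $w_0=M$, put $H_0(w)=\bot$ and
\[H_i(w)=\hull{w_0,\dots,w_{i-1}}\ \ (i\geq1),\qquad E_i(w)=H_i(w)\cup\{w_i\}.\]

\begin{claim}
There is a sequence $\kappa$ as in Lemma \ref{lem:words}(c), with $\kappa_0=M$, such that the family $\{E_i(\kappa):i\in\omega\}$ is within Hausdorff distance $2\vep$ of $\Delta_\U$.
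\end{claim}

\begin{proof}
By compactness, choose $\bot=P_0\subsetneq P_1\subsetneq\cdots$ in $C_\U$, including every $\hull{V_i}$, such that each pair $(P_j,P_{j+1})$ is a jump or satisfies $d_H(P_j,P_{j+1})\leq\vep$. Start the sequence with $M$. At stage $j$, list the mark $z$ of $(P_j,P_{j+1})$ if this pair is a jump. Then list a finite $\vep$-dense subset of $P_{j+1}$. When $P_{j+1}=\hull{V_i}$, include in it the maps $d(\cdot,v)$ for $v\in V_i$.

The hull of the maps listed before stage $j$ is an $\vep$-dense subset of $P_j$. If $(P_j,P_{j+1})$ is not a jump, every $E_i(\kappa)$ of this stage is therefore within $2\vep$ of every member of $\Delta_\U$ between $P_j$ and $P_{j+1}$. If it is a jump, the first $E_i(\kappa)$ of the stage is within $\vep$ of $P_j\cup\{z\}$. The others are within $\vep$ of $P_{j+1}$, by Lemma \ref{lem:hull}(b).
\end{proof}

Let $k=2|I|^2$, and fix a linearly ordered finite $\vep$-dense set $\mathcal N\subset\cO_k$. For a finite list $\sigma$ in $R^X$, let $\sigma^+$ be $\sigma$ followed by all the maps $O(\sigma_{t_1},\dots,\sigma_{t_k})$ with $O\in\mathcal N$, in the lexicographic order of $(O,t_1,\dots,t_k)$. For a sequence $w$, define
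\[w[0]=\emptyset,\qquad w[i+1]=(w[i]^\frown w_i)^+,\qquad w^*=\bigcup_i w[i].\]
The hull of a finite subset of $R^I$ is generated by $k$ of its elements, namely those attaining the values of $\ell$ and $u$. So by \eqref{eq:op}, when $X=I$ and $i\geq1$, the entries of $w[i]$ form an $\vep$-dense subset of $H_i(w)$.

\begin{claim}
Let $w,w'$ be sequences in $R^I$ starting with $M$, and let $r>0$. Suppose that each $E_i(w)$ is within $r$ of some $E_j(w')$, and conversely. Then $w^*\circ q$ and $w'^*\circ q'$ are termwise within $r+\vep$ for some $q,q'\in\RS_0(\omega)$.
\end{claim}

\begin{proof}
A \emph{matching} of two finite lists $\sigma,\sigma'$ is a pair of rigid surjections $q,q'$, defined on the same finite ordinal, such that $\sigma\circ q$ and $\sigma'\circ q'$ are termwise within $r+\vep$. A matching can be extended when we append to one list an entry within $r+\vep$ of an entry of the other. It can also be extended when we append to both lists entries within $r+\vep$ of each other.

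Moreover, a matching of $\sigma,\sigma'$ extends to one of $\sigma^+,\sigma'^+$. To see this, run lexicographically through the tuples $(O,t_1,\dots,t_k)$ with all $t_l$ in the domain of $q$, and pair $(O,q(t_1),\dots,q(t_k))$ with $(O,q'(t_1),\dots,q'(t_k))$. Both assignments are rigid surjections. The paired entries are within $r+\vep$ because $O$ is $1$-Lipschitz.

We maintain a matching of $w[i]$ and $w'[j]$, together with the inequality $d_H(H_i(w),H_j(w'))\leq r$, starting from $i=j=1$. Three moves are allowed.
\begin{enumerate}
\item If $w_i\in(H_j(w'))_r$, increase $i$. Indeed, $H_{i+1}(w)\subset(H_j(w'))_r$ by Lemma \ref{lem:hull}(b), so each entry of $w[i+1]$ is within $r+\vep$ of an entry of $w'[j]$.
\item If $w'_j\in(H_i(w))_r$, increase $j$ in the same way.
\item If $\rho(w_i,w'_j)\leq r$, increase both. The matching extends by the previous paragraph, and the inequality persists by Lemma \ref{lem:hull}(b).
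\end{enumerate}
From any position, $i$ can be increased after finitely many moves. Indeed, fix $j'$ such that $E_i(w)$ is within $r$ of $E_{j'}(w')$. As long as move (1) is unavailable, we must have $j\leq j'$. Then $w'_j\in E_{j'}(w')\subset(E_i(w))_r$, so move (2) or move (3) is available. Symmetrically, $j$ can be increased. Alternating between the two, we make both indices tend to infinity, and the union of the matchings gives $q$ and $q'$.
\end{proof}

Now let $\psi:\Omega\to L$ be a colouring. The distances from $\psi(x)$ to the points of a finite $\vep$-net of $L$ are $1$-Lipschitz functions of $x$. Extend them to bounded $1$-Lipschitz functions on $\U^I$, and let $\bar\psi$ be the resulting vector-valued map. On $\Omega$ we have $d(\psi(x),\psi(y))\leq\|\bar\psi(x)-\bar\psi(y)\|+2\vep$.

Fix an embedding $\iota:W\to\U$, and let $p$ be given by Lemma \ref{lem:ramsey} for $\bar\psi$ and $n=0$. The terms of $\kappa^*$ are Kat\v{e}tov and include those of $\kappa$. So by Lemma \ref{lem:words},
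\[g(s)=\iota(\kappa^*(s)\circ p)\]
defines an element of $\Emb(\U)$.

Let $x,y\in\Omega$, and put $w=(\kappa_i\circ x)_i$ and $w'=(\kappa_i\circ y)_i$. Then $g\circ x=\iota(w^*\circ p)$ and $g\circ y=\iota(w'^*\circ p)$. Since $E_i(w)=E_i(\kappa)\circ x$ and $E_i(w')=E_i(\kappa)\circ y$, the first claim shows that the second applies with $r=d_H(\chi(x),\chi(y))+5\vep$. The words $w^*\circ q$ and $w^*$ have the same $0$-pattern, and so do $w'^*\circ q'$ and $w'^*$. Hence
\[\|\bar\psi(g\circ x)-\bar\psi(g\circ y)\|\leq3\vep+(r+\vep)+3\vep.\]
This proves the proposition with $14\vep$ in place of $\vep$. \qed

\subsection{Stabilization over a finite set.}

The lower bound needs a relative form of oscillation stability. Say that two points of $\U$ are \emph{$F$-equivalent} if they have the same distance to each point of $F$. Tuples are $F$-equivalent if they are so coordinatewise.

\begin{lemma}\label{lem:stab}
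Let $F\subset\U$ be finite, $f\in\Emb(\U)$ and $\vep>0$. There are $g\in\Emb(\U)$ fixing $F$ pointwise and $Q\in C_\U$ such that $d_H(Q\circ f\circ g,\hull F)\leq\vep$.
\end{lemma}

\begin{proof}
Choose $r\in R\cap[0,\vep]$, positive if $R$ is infinite and zero otherwise. Choose $j\geq1$ with $f(F)\subset(V_j)_r$. Put $Q=\hull{V_j}$ and $\psi(s)=(d(f(s),v))_{v\in V_j}$. Take $\vep'>0$ so small that any two elements of $R$ differing by at most $3\vep'$ are within $r$ for $\ominus$. Let $G$ be the rounding set for $\vep'$.

Write $F=\{s_0,\dots,s_{n-1}\}$. Let $\kappa$ list first the maps $d(\cdot,s_t)$ for $t<n$. Then, for $i=0,1,\dots$ in turn, let it list the maps $\max(d(\cdot,v_i),c)$, with $c$ running through $G$ in decreasing order. Lemma \ref{lem:words}(c) applies to $\kappa$. The $n$-pattern of $\kappa(s)$ consists of the rounded distances from $s$ to $F$, followed by all of $G$ in decreasing order. So $F$-equivalent points have the same pattern.

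Choose an embedding $\iota:W\to\U$ with $\iota(\kappa(s))=s$ for $s\in F$. Let $p$ be given by Lemma \ref{lem:ramsey} for $n$, $\psi$ and $\vep'$, and put $g(s)=\iota(\kappa(s)\circ p)$. For $t<n$, the words $\kappa(s_t)\circ p$ and $\kappa(s_t)$ agree up to position $t$, where they vanish. By Lemma \ref{lem:words}(a), $g$ fixes $F$.

Let $v\in V_j$ and $z=d(f(g(\cdot)),v)$. This is a Kat\v{e}tov map, and its values at $F$-equivalent points are within $r$ of each other. Let $s,s'\in\U$, and let $\lambda$ be $\ell_F(s,s')$ or $u_F(s,s')$. The map equal to $d(s',\cdot)$ on $F$ and to $\lambda$ at $s$ is Kat\v{e}tov on $F\cup\{s\}$. So some point $F$-equivalent to $s'$ lies at distance $\lambda$ from $s$. The two choices of $\lambda$ give
\[z(s)\leq z(s')\oplus\ell_F(s,s')\oplus r,\qquad u_F(s,s')\leq z(s)\oplus z(s')\oplus r.\]
By Lemma \ref{lem:hull}(b), $z\in(\hull F)_r$. These maps $z$ generate $Q\circ f\circ g$, so $Q\circ f\circ g\subset(\hull F)_r$.

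Conversely, for $s\in F$, the map $d(\cdot,s)=d(f(g(\cdot)),f(s))$ is within $r$ of one of the maps $z$. Hence $\hull F\subset(Q\circ f\circ g)_r$.
\end{proof}

\subsection{From stabilization to persistence: Proof of Proposition \ref{prop:lower}.}

Fix $f\in\Emb(\U)$ and a diary $\Delta$ on $A$, with chain $C$. For each fork of $C$, fix a triple $(a,b,e)$ as in Lemma \ref{lem:jump}(c). A mark at this fork is determined by whether $a<_eb$.

\begin{claim}
Let $\bot=P_0\subsetneq\dots\subsetneq P_k$ be members of $C$, and let $\vep>0$. There is $x\in\Emb(A,\U)$ such that:
\begin{enumerate}[(i)]
\item each $P_j$ is within $\vep$ of a cell of $\chi(f\circ x)$;
\item if $(P_{j-1},P_j)$ is a fork with triple $(a,b,e)$, then $\chi(f\circ x)$ and $\Delta$ compare $a$ and $b$ in the same way for $<_e$.
\end{enumerate}
\end{claim}

The claim suffices. Apply it with $\vep\to0$ to increasing finite subchains whose union is dense in $C$ and contains both ends of each of the countably many forks. We obtain diaries $\chi(f\circ x_n)$, and by Proposition \ref{prop:compact} we may assume that they converge, in the strong sense, to some $\Delta'\in\cD(A)$. By (i), the chain of $\Delta'$ contains $C$, so it equals $C$. By (ii), $\Delta'$ and $\Delta$ have the same marks at all forks. Hence $\Delta'=\Delta$ by Lemma \ref{lem:count}.

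\begin{proof}[Proof of the claim]
Decrease $\vep$ so that, for each of the finitely many thresholds $e$ occurring in (ii), every element of $R\cap[0,\vep]$ is at most $e$. We construct finite sets $\emptyset=F_0\subset F_1\subset\dots\subset F_k$ in $\U$, embeddings $x_j\in\Emb(A,\U)$, embeddings $g_j\in\Emb(\U)$ fixing $F_j$, and cells $Q_j\in C_\U$. With $f_j=f\circ g_1\circ\dots\circ g_j$, we require that $x_j$ be $F_{j-1}$-equivalent to $x_{j-1}$ and that
\[\hull{F_j}\circ x_j=P_j,\qquad d_H(Q_j\circ f_j,\hull{F_j})\leq\vep.\]
Start with any $x_0$ and with $Q_0=\bot$. At step $j$, once $F_j$ is chosen, $g_j$ and $Q_j$ are given by Lemma \ref{lem:stab} applied to $F_j$ and $f_{j-1}$. For each threshold $e$ under consideration, the choice of $\vep$ then gives
\begin{equation}\label{eq:transfer}
\ell_{Q_j}(f_j(s),f_j(s'))\leq e\iff\ell_{F_j}(s,s')\leq e\qquad(s,s'\in\U).
\end{equation}

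If $(P_{j-1},P_j)$ is not a fork, put $x_j=x_{j-1}$. Obtain $F_j$ by adding to $F_{j-1}$ points which realize, over $x_j$, a finite set of generators of $P_j$.

Now suppose that $(P_{j-1},P_j)$ is a fork, with triple $(a,b,e)$ and leading maps $z=c\oplus\ell'(a,\cdot)$ and $z'=c\oplus\ell'(b,\cdot)$. The idea is to realize both leading maps with a single point, and to choose between them only after stabilizing. Write $y=x_{j-1}$. Let $o\in\U$ realize the largest Kat\v{e}tov extension of $z$ from $y(A)$ to $y(A)\cup F_{j-1}$, and let $o'$ do the same for $z'$. For $s\in F_{j-1}$, the map $d(y(\cdot),s)$ belongs to $P_{j-1}\subset P_j$. Therefore
\[d(o,s)=\min_{a'\in A}\ c\oplus\ell'(a,a')\oplus d(y(a'),s)=c\oplus d(y(a),s),\]
and likewise $d(o',s)=c\oplus d(y(b),s)$. These two numbers are equal, because $\ell(a,b)\leq e$ and $c\oplus e=c$. So some isometry of $\U$ fixes $F_{j-1}$ and sends $o'$ to $o$. It sends $y$ to an $F_{j-1}$-equivalent embedding $y'$, and we have
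\[d(y(\cdot),o)=z,\qquad d(y'(\cdot),o)=z'.\]
Put $F_j=F_{j-1}\cup\{o\}$, so that $\hull{F_j}\circ y=\hull{F_j}\circ y'=P_j$, and take $g_j$ and $Q_j$ as above. Since $z(a)=z'(b)$ and $z(b)=z'(a)$,
\[\ell_{F_j}(y(a),y'(b))\leq e,\qquad\ell_{F_j}(y(b),y'(a))\leq e,\qquad\ell_{F_j}(y(a),y(b))>e.\]
By \eqref{eq:transfer} and \eqref{eq:order},
\[f_j(y(a))<_ef_j(y(b))\iff f_j(y'(b))<_ef_j(y'(a)).\]
So $\chi(f_j\circ y)$ and $\chi(f_j\circ y')$ compare $a$ and $b$ in opposite ways. Let $x_j$ be whichever of $y,y'$ agrees with $\Delta$.

Finally, put $x=g_1\circ\dots\circ g_k\circ x_k$. For each $j$ we have $f\circ x=f_j\circ x'$, where $x'=g_{j+1}\circ\dots\circ g_k\circ x_k$ is $F_j$-equivalent to $x_j$. So $Q_j\circ f\circ x$ is within $\vep$ of $\hull{F_j}\circ x'=P_j$, which is (i). At a fork, \eqref{eq:transfer} and \eqref{eq:order} show that $\chi(f_j\circ x')$ and $\chi(f_j\circ x_j)$ compare $a$ and $b$ in the same way. This is (ii).
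\end{proof}

\section{The spaces $\s$ and $\s_m$.}\label{sec:results}

\subsection{Proof of Theorem \ref{thm:sphere}.}

For $R=[0,1]$, the metric $\ominus$ is the usual one, and $R_\delta=\{1\}$ for every $\delta>0$. A maximal new map of a jump would thus be the constant $1$, which belongs to every cell. So there are no jumps, the diaries are exactly the maximal chains, and Theorem \ref{thm:colouring} applies. \qed

\subsection{Proof of Theorem \ref{thm:Sm}.}

Rescale so that $R=\{0,1,\dots,m\}$. The thresholds are $0$ and $m$. So every fork splits a class of the equivalence relation $\ell=0$.

Conversely, let $(P,P')$ be a jump which splits such a class $B$. Let $B_1\subsetneq B$ be a class of the relation $\ell'=0$, and put $B_2=B\smallsetminus B_1$. For $i=1,2$, let $z_i$ be equal to $m-1$ on $B_i$ and to $m$ elsewhere. Since $2(m-1)\geq m$, both maps belong to $P'$, and both are new. As $P'=\hull{P\cup\{z_1\}}$, the classes of $\ell'=0$ are those of $\ell=0$, with $B$ replaced by $B_1$ and $B_2$. Every new map takes two different constant values on $B_1$ and $B_2$, so it lies below $z_1$ or below $z_2$. Thus $z_1$ and $z_2$ are the leading maps, and the jump is a fork.

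The forks are therefore exactly the jumps which increase the number of classes, and each increases it by one. Along a maximal chain this number goes from $1$ to $n$. So every maximal chain has $n-1$ forks, and Theorem \ref{thm:main} gives the result. \qed

\medskip
For example, a two-point subspace of $\s_2$ has two maximal chains of cells. Its degree is $4$ for embeddings, that is, $2$ for copies, which is the known value for the Rado graph.

\section{Concluding remarks and open problems.}\label{sec:open}

When $A$ is a point, $\cP(A)$ is a chain and each jump has one leading map. So $\cD(A)$ is a singleton for every admissible $R$, and we recover the theorems of \cite{NS,Sa2,Sa3} quoted in the Introduction.

For general $A$, the diameter of $\cD(A)$ is the exact amount by which oscillation stability fails. By Proposition \ref{prop:upper}, every bounded $1$-Lipschitz real function on $\Emb(A,\U)$ has oscillation at most $\operatorname{diam}\cD(A)+\vep$ on some copy of $\U$. By Proposition \ref{prop:lower}, the functions $x\mapsto d_H(\chi(x),\Delta)$ show that this is optimal.

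All our colourings are restrictions of the single diary $\Delta_\U$. For finite $R$, they therefore form a big Ramsey structure in the sense of Zucker \cite{Z}.

Two kinds of Urysohn spaces are not covered. The unbounded ones are not oscillation stable (see \cite{Sa2}). For the bounded ones with infinitely many distances and $0$ isolated in $R$, the metric $\ominus$ is not compact and our method does not apply.

\medskip
\textbf{Question.} If $R$ is infinite and bounded and $0$ is isolated in $R$, must some finite subspace of $\U_R$ have infinite big Ramsey degree?

\medskip
\textbf{Question.} For an $n$-point subspace $A$ of $\s_m$, how does the number of maximal chains of $\cP(A)$ grow with $m$ and $n$?

\section{Appendix - Proof of Proposition \ref{prop:compact}.}

Let $\Delta_n\in\cD_I$ have chain $C_n$. Passing to a subsequence, assume that $(C_n)$ converges to a compact family $C$. By Lemma \ref{lem:hull}(b), $C$ is a chain of hulls containing $\bot$. Its largest member is the limit of the largest members of the $C_n$. So it satisfies $\ell=u=d$, where $d$ is the limit of the corresponding pseudometrics, and it equals $\Kat(A)$ for $A=(I,d)$. This also shows that each $\cD(A)$ is closed in $\cD_I$.

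Let $P\subsetneq P'$ be consecutive in $C$. For large $n$, the chain $C_n$ splits into a closed initial segment near $\{Q\in C:Q\subset P\}$ and a closed final segment near $\{Q\in C:Q\supset P'\}$. The last member $P_n$ of the former and the first member $P'_n$ of the latter form a jump, and they converge to $P$ and $P'$. Each $z\in P'\smallsetminus P$ is a limit of maps $z_n\in P'_n\smallsetminus P_n$, so
\[\hull{P\cup\{z\}}=\lim_n\hull{P_n\cup\{z_n\}}=\lim_nP'_n=P'.\]
Thus $(P,P')$ is a jump. It follows that $C$ is a maximal chain of $\cP(A)$.

Choose $\delta\in R$ with $\delta<d_H(P,P')$, positive exactly when $R$ is infinite. We check that, for large $n$, the jumps $(P_n,P'_n)$ and $(P,P')$ have the same new maps in the finite set $R_\delta^I$. A map which is new for infinitely many $n$ lies at distance $d_H(P_n,P'_n)$ from $P_n$ for those $n$, so it is new for $(P,P')$. Conversely, let $z\in R_\delta^I$ be new for $(P,P')$, and take $z_n\to z$ as above. For large $n$,
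\[z\leq z_n\oplus\delta\leq z\oplus\delta\oplus\delta=z,\]
so $z=z_n\oplus\delta$ is new for $(P_n,P'_n)$. Hence, for large $n$, the two jumps have the same maximal new maps, and so the same leading maps.

The chain $C$ has countably many jumps. By diagonalization, we may assume that for each of them the mark of $(P_n,P'_n)$ is eventually constant, and we use this value to mark $(P,P')$. If $\ell(a,b)\leq e<\ell'(a,b)$ at $(P,P')$ for a threshold $e$, then the same holds at $(P_n,P'_n)$ for large $n$. So each relation $a<_eb$ of the marked chain $C$ eventually holds in $\Delta_n$. Coherence at a jump is expressed by a single such relation, which depends only on the leading maps and the mark. Hence the marking of $C$ is coherent. Let $\Delta$ be its diary.

It remains to check that $\Delta_n\to\Delta$. Every member of $\Delta$ is a limit of members of the $\Delta_n$. Conversely, suppose that along a subsequence some jumps $(Q_n,Q'_n)$ of $C_n$, with marks $y_n$, converge to a pair $(Q,Q')$. If $Q=Q'$, then $Q_n\cup\{y_n\}\to Q\in C$. Otherwise $Q$ and $Q'$ are consecutive in $C$, and the $(Q_n,Q'_n)$ are eventually the jumps considered above. Then $Q_n\cup\{y_n\}$ converges to $Q\cup\{y\}$, where $y$ is the mark of $(Q,Q')$. So every limit point of members of the $\Delta_n$ belongs to $\Delta$. \qed

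\begin{thebibliography}{99}

\bibitem{BCDHKVZ} M. Balko, D. Chodounsk\'y, N. Dobrinen, J. Hubi\v{c}ka, M. Kone\v{c}n\'y, L. Vena and A. Zucker, \emph{Exact big Ramsey degrees for finitely constrained binary free amalgamation classes}, J. Eur. Math. Soc. 28 (2026), 2101--2150.

\bibitem{BCHKNV} M. Balko, D. Chodounsk\'y, J. Hubi\v{c}ka, M. Kone\v{c}n\'y, J. Ne\v{s}et\v{r}il and L. Vena, \emph{Big Ramsey degrees and forbidden cycles}, arXiv:2105.12184.

\bibitem{BRHK1} T. Bice, N. de Rancourt, J. Hubi\v{c}ka and M. Kone\v{c}n\'y, \emph{Big Ramsey degrees in the metric setting}, EUROCOMB'23, 134--141, arXiv:2303.14577.

\bibitem{BRHK2} T. Bice, N. de Rancourt, J. Hubi\v{c}ka and M. Kone\v{c}n\'y, \emph{Oscillation stability by the Carlson--Simpson theorem}, arXiv:2501.18552.

\bibitem{CS} T. J. Carlson and S. G. Simpson, \emph{A dual form of Ramsey's theorem}, Adv. Math. 53 (1984), 265--290.

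\bibitem{Hu} J. Hubi\v{c}ka, \emph{Big Ramsey degrees using parameter spaces}, Adv. Math. 478 (2025), arXiv:2009.00967.

\bibitem{KPT} A. S. Kechris, V. Pestov and S. Todorcevic, \emph{Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups}, Geom. Funct. Anal. 15 (2005), 106--189.

\bibitem{LSV} C. Laflamme, N. W. Sauer and V. Vuksanovic, \emph{Canonical partitions of universal structures}, Combinatorica 26 (2006), 183--205.

\bibitem{LN} J. Lopez-Abad and L. Nguyen Van Th\'e, \emph{The oscillation stability problem for the Urysohn sphere: A combinatorial approach}, arXiv:0706.1326.

\bibitem{N} L. Nguyen Van Th\'e, \emph{Big Ramsey degrees and divisibility in classes of ultrametric spaces}, Canad. Math. Bull. 51 (2008), 413--423.

\bibitem{NS} L. Nguyen Van Th\'e and N. W. Sauer, \emph{The Urysohn sphere is oscillation stable}, Geom. Funct. Anal. 19 (2009), 536--557.

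\bibitem{Sa1} N. W. Sauer, \emph{Distance sets of universal and Urysohn metric spaces}, arXiv:1107.4794.

\bibitem{Sa2} N. W. Sauer, \emph{Vertex partitions of metric spaces with finite distance sets}, Discrete Math. 312 (2012), 119--128.

\bibitem{Sa3} N. W. Sauer, \emph{Oscillation of Urysohn type spaces}, arXiv:1203.6024.

\bibitem{Z} A. Zucker, \emph{Big Ramsey degrees and topological dynamics}, Groups Geom. Dyn. 13 (2019), 235--276.

\end{thebibliography}

\end{document}
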